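\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example*}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\UU}{\mathrm{U}(1)}
\newcommand{\g}{\mathfrak g}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[$\SU$-representations of concordance groups]
{On $\SU$-representations of the group of a locally flat concordance}
\author{Claude}
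\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_0$ be a knot in $S^3$, and let $W$ be the exterior of a topologically locally flat concordance from $K_0$ to a knot $K_1$. We show that if $K_0$ has non-zero signature, then $\pi_1(W)$ has an $\SU$-representation which is trace-free on meridians and irreducible on both knot groups. Daemi and Scaduto proved this for smooth concordances by instanton Floer theory. Our result holds also for Levine--Tristram signatures, with the corresponding trace of the meridian, and for homology concordances. Moreover the representation can be joined to the trivial one by a path. The proof counts flat connections on a simplicial model of the double of $W$. Applications to concordance groups, $A$-polynomials and double branched covers are given.
\end{abstract}

\maketitle

\section{Introduction}
The aim of this paper is to show that the signature of a knot forces irreducible $\SU$-representations of its group to extend over every concordance, without any smoothness assumption. We define a signed count of representations for the double of a locally flat concordance, and then we identify this count with the signature.

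In dimension three the relation between signatures and representations is classical. X.-S.~Lin~\cite{Lin} counted with signs the irreducible $\SU$-characters of a knot group which vanish on meridians, and obtained half the signature. C.~Herald~\cite{Her}, and M.~Heusener and J.~Kroll~\cite{HK}, showed that the count for the meridional trace $2\cos\alpha$ gives in the same way the Levine--Tristram signature at $e^{2i\alpha}$. Since signatures are concordance invariants, one may ask whether the representations themselves survive in the exterior of a concordance.

A.~Daemi and C.~Scaduto~\cite[Section~1]{DS} asked when complements of knotted spheres and annuli have non-abelian $\SU$-representations. For a \emph{smooth} concordance from a knot with non-zero signature, they found a trace-free representation which is irreducible on both ends \cite[Theorems~5 and~6]{DS}. H.~Imori~\cite{Imo} extended their theory to other meridional traces, and applied it to smooth concordances from torus knots. Afterward Daemi, Imori, K.~Sato, Scaduto and M.~Taniguchi obtained non-abelian representations for smooth concordances from a non-zero Levine--Tristram signature \cite[Theorem~1.16]{DISST}. These results rest on singular instanton Floer theory and its Chern--Simons filtration.

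The hypothesis and the conclusion of the Daemi--Scaduto theorem both make sense for locally flat concordances. To our knowledge it was not known whether the theorem holds for them. Its analogue without a knot does depend on smoothness. By C.~Taubes~\cite{Tau}, no smooth homology cobordism from the Poincar\'e sphere to itself is simply connected, while the work of M.~Freedman~\cite{FQ} gives a simply connected topological one.

We show that for knots in $S^3$ smoothness is not needed (Theorem~\ref{thm:main}). Let $W$ be the exterior of a locally flat concordance, or homology concordance, from $K_0\subset S^3$ to $K_1$. Suppose that $e^{2i\alpha}$ is a root of neither Alexander polynomial and that the Levine--Tristram signature of $K_0$ at $e^{2i\alpha}$ is not zero. Then \emph{$\pi_1(W)$ has an $\SU$-representation with meridional trace $2\cos\alpha$ which is irreducible on both knot groups}. It can be chosen in the path component of the trivial representation, which is not part of the smooth statements above. We assume nothing about multiplicities of Alexander roots or about singularities of character varieties.

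We double the concordance to obtain a torus in a homology $S^1\times S^3$. For smooth tori, M.~Echeverria~\cite{Ech} counted flat connections on the complement in the manner of M.~Furuta and H.~Ohta~\cite{FO}, and L.~Ma~\cite{Ma} related this count to a signature. They replace the overdetermined flatness equation by the anti-self-duality equation, which is not available to us. Instead we work on a finite complex and discard a negative definite half of the obstruction space. This device is due to D.~Borisov and D.~Joyce~\cite{BJ} in the theory of Calabi--Yau fourfolds. It works because obstruction classes are isotropic, as in the work of J.~Oh and R.~Thomas~\cite{OT}. Elliptic theory enters only in the proof that the remaining half is orientable. That is a linear question, and it can be decided on a stable smoothing.

\paragraph{Organization}
Section~\ref{sec:prelim} fixes notations and recalls known results. Section~\ref{sec:pol} contains the linear algebra of halving an obstruction space. In Section~\ref{sec:flat} we construct the reduced flatness equation and prove orientability. Section~\ref{sec:ab} finds the signature in the linearization along the abelian representations. The main theorem is proved in Section~\ref{sec:main}, and the last section gives applications.

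\section{Preliminaries}\label{sec:prelim}
\subsection{General notations}
We regard $\SU$ as the unit quaternions, with $\UU=\{e^{i\theta}\}$. The Lie algebra is $\g=i\R\oplus L$, where $L=\C j$. Conjugation by $e^{i\theta}$ acts on $L$ as multiplication by $e^{2i\theta}$. We put $R(Y)=\mathrm{Hom}(\pi_1(Y),\SU)$. An element of $R(Y)$ is irreducible if and only if it is not abelian.

In what follows a \emph{concordance} is a locally flat annulus joining knots $K_0\subset S^3$ and $K_1\subset\Sigma$ in a compact oriented topological $4$-manifold, which is an integral homology cobordism from $S^3$ to a homology sphere $\Sigma$. The main case is that of $S^3\times[0,1]$. The annulus has a normal disk bundle \cite[Section~9.3]{FQ}, and we denote its exterior by $W$. Then
\[
\partial W=E_0\cup (T^2\times[0,1])\cup E_1,
\]
where $E_k$ is the exterior of $K_k$. The spaces $W$, $E_0$, $E_1$ are homology circles, with first homology generated by the meridian $\mu$.

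Let $\C_\omega$ be the local system on which $\mu$ acts by $\omega\in S^1$. We call $\alpha\in(0,\pi)$ \emph{regular} if $W$, $E_0$ and $E_1$ are acyclic with coefficients in $\C_\omega$ for $\omega=e^{2i\alpha}$. The Alexander modules of a compact homology circle are torsion, so all but finitely many $\alpha$ are regular.

We write $\sigma(\alpha)$ for the Levine--Tristram signature of $K_0$ at $e^{2i\alpha}$. It is locally constant where $\Delta_{K_0}(e^{2i\alpha})\ne0$, it vanishes for small $\alpha>0$, and $\sigma(\pi/2)$ is the ordinary signature. We use its standard four-dimensional description (see~\cite{Con}). Push a Seifert surface $F$ of genus $g$ for $K_0$ into the $4$-ball, and let $B$ be its exterior, so that $\partial B=E_0\cup(F\times S^1)$. For $\omega=e^{2i\alpha}\ne1$, both $H^*(B;\C_\omega)$ and $H^*(B,\partial B;\C_\omega)$ are concentrated in degree $2$ and have dimension $2g$. The Hermitian cup product on the latter has signature $\sigma(\alpha)$.

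\subsection{Review on abelian representations}
The next fact is well known; compare~\cite{Kla}.

\begin{lemma}\label{lem:isolated}
Let $\rho\in R(E_k)$ be abelian with $\rho(\mu)=e^{i\alpha}$, where $\alpha\in[0,\pi]$ and $\Delta_{K_k}(e^{2i\alpha})\neq0$. Then every representation near $\rho$ is abelian. Moreover, if $\alpha>0$ is small enough, every element of $R(E_0)$ with meridional trace $2\cos\alpha$ is abelian.
\end{lemma}
\begin{proof}
The space of $1$-cocycles of $\pi_1(E_k)$ with coefficients in $\g$ has dimension $3$ at $\rho$. Hence near $\rho$ the set $R(E_k)$ is contained in a $3$-manifold. The abelian representations form a copy of $\SU$, so they fill a neighbourhood of $\rho$. The second assertion follows from the case $\alpha=0$ by compactness, since $\mu$ normally generates $\pi_1(E_0)$.
\end{proof}

\subsection{Review on index classes and smoothing}
Consider a continuous family of Fredholm complexes over a compact space $\Theta$, exact over a closed subset $\Theta_0$. It has an index class in $KO(\Theta,\Theta_0)$, or in $K(\Theta,\Theta_0)$ in the complex case. This class is invariant under homotopies and under chain maps which are fibrewise quasi-isomorphisms~\cite{Seg}. We also use the following three theorems.
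\begin{enumerate}
\item[(I)] A compact topological manifold has the homotopy type of a finite complex~\cite{Wes}.
\item[(II)] A compact oriented topological $4$-manifold becomes smoothable after connected sum with a suitable closed simply connected topological $4$-manifold \cite[Section~8.6]{FQ}.
\item[(III)] On a closed oriented smooth $4$-manifold, the index class of the operators $d_A^*\oplus d_A^+$ on $\g$-valued $1$-forms has $w_1=0$ over every loop of $\SU$-connections modulo gauge \cite[Section~3]{Don87}.
\end{enumerate}

\section{Quadratic complexes and polarizations}\label{sec:pol}
In this section we construct a finite dimensional substitute for the projection to self-dual forms. The base $\Theta$ is a compact metrizable space, and the cohomology of our complexes is allowed to jump. Everything holds, with the same proofs, for complex bundles and Hermitian forms.

\subsection{Existence of polarizations}
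\begin{definition}
A \emph{quadratic complex} over $\Theta$ is a finite complex $C^0\to C^1\to C^2\to\cdots$ of Euclidean vector bundles, with a continuous symmetric form $q$ on $C^2$ such that $q(dC^1,\cZ)=0$ in every fibre. Here $\cZ=\ker(d\colon C^2\to C^3)$. The complex is \emph{self-dual} if, in every fibre, $q$ is non-degenerate on $H^2$ and $\dim H^p=\dim H^{4-p}$ for all $p$.
\end{definition}

A subspace $N$ of a fibre of $C^2$ is called \emph{negative} if $q$ is negative definite on $N\cap\cZ$. By compactness of unit spheres, this is an open condition in the Grassmann bundle. Let $h^\pm$ be the positive and negative indices of $q$ on $H^2$, and let $r_p$ be the rank of $d$ on $C^p$. The largest dimension of a negative subspace is
\[
\nu=h^-+r_2 .
\]
By openness, $\nu$ is a lower semicontinuous function on $\Theta$.

\begin{definition}
A \emph{polarization} is a subbundle $N\subset C^2$ all of whose fibres are negative and of dimension $\nu$.
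\end{definition}

\begin{lemma}\label{lem:const}
If $C$ is self-dual, then $\nu$ is locally constant.
\end{lemma}
\begin{proof}
Put $c^p=\rank C^p$ and $h^p=\dim H^p$. We have
\[
r_1=c^1-c^0+h^0-h^1,\qquad r_2=(c^3-c^4+\cdots)+h^4-h^3,
\]
so $r_2-r_1$ is locally constant. The function $h^++r_2$ is lower semicontinuous, being the function $\nu$ for $-q$. Its sum with $\nu$ is $h^2+2r_2=c^2+r_2-r_1$. Hence both functions are locally constant.
\end{proof}

\begin{lemma}\label{lem:exist}
If $\nu$ is locally constant, then polarizations exist and any two are homotopic. The same holds for invariant polarizations when a compact group acts on all the data.
\end{lemma}
\begin{proof}
For $\epsilon,\lambda>0$ put $Q(c)=q(c,c)+\epsilon|c|^2-\lambda|dc|^2$. A subspace on which $Q\le0$ is negative, and so has dimension at most $\nu$. Conversely, $Q$ is negative definite on a given negative subspace when $\epsilon$ is small and $\lambda$ is large. This persists for nearby subspaces, for smaller $\epsilon$ and for larger $\lambda$. By compactness, one pair $(\epsilon,\lambda)$ makes the negative index of $Q$ at least $\nu$ in all fibres. Then $Q$ is non-degenerate of negative index $\nu$, and the sum $N_Q$ of its negative eigenspaces is a polarization.

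Given two polarizations, we choose $(\epsilon,\lambda)$ so that $Q$ is negative definite on both. Each is the graph of a map $\phi\colon N_Q\to N_Q^\perp$, and the graphs of $t\phi$, $0\le t\le1$, join it to $N_Q$ through polarizations. These constructions are invariant under the group.
\end{proof}

\subsection{The index class of a quadratic complex}
For a polarization $N$ we set $C^+=C^2/N$ and
\[
C_N=(C^0\to C^1\to C^+).
\]
Since $\dim N=\nu$, we have $N+\cZ=C^2$, and $N\cap\cZ$ maps isomorphically to a maximal negative definite subspace $H^-\subset H^2$. Therefore the cohomology groups of $C_N$ are
\begin{equation}\label{eq:CN}
H^0,\qquad H^1,\qquad H^2/H^- .
\end{equation}
We write $\ind^+C$ for the index class of $C_N$, relative to a given closed set $\Theta_0$ over which $H^0$, $H^1$ and $H^2$ vanish. By Lemma~\ref{lem:exist} it does not depend on $N$. We shall compute it by the following lemma.

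\begin{lemma}\label{lem:compare}
Let $C$ be a quadratic complex, let $\cK=(\cK^0\to\cK^1\to\cK^2)$ be a family of Fredholm complexes, and let $f\colon(C^0\to C^1\to C^2)\to\cK$ be a continuous chain map. Suppose that in every fibre
\begin{enumerate}
\item $f$ induces isomorphisms on $H^0$ and $H^1$;
\item $H^2(C)\to H^2(\cK)$ is onto, and its kernel is a maximal negative definite subspace.
\end{enumerate}
Then $C$ has a polarization, and $\ind^+C=\ind\cK$.
\end{lemma}
\begin{proof}
The mapping cone
\[
C^0\to C^1\oplus\cK^0\to C^2\oplus\cK^1\to\cK^2
\]
is exact except at the third term. Its cohomology there is $\Gamma=\ker(C^2/dC^1\to H^2(\cK))$, of dimension $h^-+r_2=\nu$. Exactness at the other terms implies that cocycles and coboundaries at the third term form subbundles. Thus $\Gamma$ is a vector bundle, and it lifts to cocycles. We obtain bundle maps $\iota\colon\Gamma\to C^2$ and $\kappa\colon\Gamma\to\cK^1$ with $f\iota=d\kappa$, where $\iota$ lifts the inclusion $\Gamma\subset C^2/dC^1$.

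Put $N=\iota(\Gamma)$. Then $N\cap\cZ$ injects into the kernel in (2), so $N$ is a polarization. Consider the complex $C^0\to C^1\oplus\Gamma\to C^2$ with second differential $d+\iota$. Its projection to $C_N$ is a quasi-isomorphism, and so is its map $(f,f+\kappa,f)$ to $\cK$.
\end{proof}

Taking $\cK=C'_N$, we see that $\ind^+C=\ind^+C'$ whenever $C'$ has a polarization and there is a quasi-isomorphism $C\to C'$ preserving the forms on $H^2$.

\section{Flat connections on the double of a concordance}\label{sec:flat}
The main results of this section are Propositions~\ref{prop:zeros} and~\ref{prop:orient}. Together they present the flat connections on the double as the zero set of a section of an oriented bundle.

\subsection{The configuration space}\label{subsec:config}
Let $Z_{\rm top}$ be obtained by joining $W$ to $-W$ by the two collars $E_0\times[0,1]$ and $E_1\times[0,1]$. Its boundary is a $3$-torus $T$. Let $D=T^2\times D^2$ be the corresponding double of the normal disk bundle. Then $Z_{\rm top}\cup_TD$ is the double of the ambient cobordism, and has the homology of $S^1\times S^3$. It contains two \emph{necks} $S_k\times[0,1]$, where $S_0=S^3$ and $S_1=\Sigma$.

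By (I) and a mapping cylinder construction, $W$ is homotopy equivalent relative to $\partial W$ to a finite simplicial complex containing $\partial W$. We substitute this complex for both copies of $W$, and obtain finite simplicial complexes $Z$ and $X=Z\cup_TD$. We subdivide so that $D$ is a full subcomplex, order the vertices, and fix simplicial chains representing the fundamental classes of the pieces. We also fix integral $1$-cocycles $m$ on $Z$ and $n$ on $X$, such that $m(\mu)=1$ and $n$ is dual to $S_0$. They give a basis of $H^1(Z;\Z)$, and $H_1(Z;\Z)\cong\Z^2$.

Fix an interval $I=[\alpha_0,\alpha_1]\subset(0,\pi)$ with regular endpoints. A \emph{configuration} is a triple $x=(\alpha,A,u)$. Here $\alpha\in I$, the function $A$ assigns elements of $\SU$ to the edges of $Z$, the function $u$ assigns elements of $\UU$ to the edges of $D$, and
\[
A=e^{i\alpha m}u\quad\text{on the edges of }T.
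\]
The configurations form a manifold $V$, which is a product of $I$ with copies of $\UU$ and $\SU$. The gauge group $\cG$ has a factor $\UU$ for each vertex of $D$ and a factor $\SU$ for each other vertex.

We call $x$ \emph{flat} if $A$ and $u$ have trivial holonomy around all triangles. The flat configurations form a compact semi-algebraic set $R$. We have
\[
R/\cG=\{\rho\in R(Z)\mid\rho(\mu)=e^{i\alpha}\text{ for some }\alpha\in I\}/\UU,
\]
because such a $\rho$ maps $\pi_1(T)$ into the centralizer $\UU$ of $\rho(\mu)$. The abelian representations are given by
\begin{equation}\label{eq:abelian}
(\alpha,\ e^{i(\alpha m+tn)},\ e^{itn}),\qquad(\alpha,t)\in\A:=I\times\R/2\pi\Z .
\end{equation}
We denote by $R'$ the connected component of $R$ which contains them.

For flat $x$, let $C$ be the complex of pairs of cochains in $C^*(Z;\g)$, twisted by $A$, and in $C^*(D;i\R)$, which agree on $T$. Thus $C^p$ is a fixed vector space, with a summand $i\R$ for each $p$-simplex of $D$ and a summand $\g$ for each other $p$-simplex. Let $q$ be the symmetrized cup product, formed with the inner product of $\g$ and evaluated on $[Z]+[D]$. Then $C$ is a $\cG$-equivariant quadratic complex over $R$.

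\begin{lemma}
The quadratic complex $C$ is self-dual.
\end{lemma}
\begin{proof}
There are exact sequences
\begin{gather*}
0\to C^*(Z,T;\g)\to C\to C^*(D;i\R)\to0,\\
0\to C^*(D,T;i\R)\to C\to C_Z\to0,
\end{gather*}
where $C_Z\subset C^*(Z;\g)$ consists of the cochains which are $i\R$-valued on $T$. As $e^{2i\alpha}\ne1$, the torus $T$ is acyclic with coefficients in $L$. Hence $C_Z$ computes $H^*(Z;\g)$. The cup product pairs the two long exact sequences. The lemma follows from Poincar\'e--Lefschetz duality for $Z$ and $D$ and the five lemma.
\end{proof}

The \emph{curvature} $s\colon V\to C^2$ assigns to each triangle the imaginary part of the holonomy around it, based at its first vertex. This map is semi-algebraic, analytic and $\cG$-equivariant. Near $R$ its zero set is $R$. At a flat point, its derivative with $\alpha$ fixed is $d\colon C^1\to C^2$.

\subsection{Isotropy of obstruction classes}
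The next lemma takes the place of the Chern--Weil formula. The passage from cochains to forms in its proof follows the deformation theory of~\cite{GM}.

\begin{lemma}\label{lem:isotropic}
Suppose that $x_j\to x\in R$, that $s(x_j)\ne0$, and that $s(x_j)/|s(x_j)|\to c$. Then, in the complex at $x$, we have $dc=0$ and $q(c,c)=0$.
\end{lemma}
\begin{proof}
Apply the curve selection lemma~\cite{Mil} to the graph of $s/|s|$. We obtain an analytic arc $x(z)$ with $x(0)=x$ such that, after multiplying $c$ by a positive number,
\[
s(x(z))=z^kc+O(z^{k+1})\qquad\text{for some }k\geq1.
\]

Let $\Omega$ be the de Rham version of $C$ at $x$. Its elements are pairs of piecewise smooth forms, $\g$-valued on $Z$ and $i\R$-valued on $D$, which agree on $T$. By the simplicial de Rham theorem and the five lemma, integration $\int\colon\Omega\to C$ is a surjective quasi-isomorphism, and it respects products in cohomology. In particular its kernel is acyclic.

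Choose a $\g$-valued $1$-form $\widetilde m$ on $Z$ whose restriction to $T$ is closed and $i\R$-valued and integrates to $im$. Put $\delta=\alpha(z)-\alpha(0)$. For a formal series $b\in z\Omega^1[[z]]$, we add to the flat connection $x$ the form $a=\delta\widetilde m+b$ on $Z$ and the form $b$ on $D$. The curvatures are $da+\frac12[a\wedge a]$ and $db$. They agree on $T$, so they define $F_b\in z\Omega^2[[z]]$.

We claim that for $1\le j\le k$ there is $b$ such that $F_b=O(z^j)$ and the parallel transports along the edges agree with $x(z)$ modulo $z^{j+1}$. For $j=1$ this follows from the surjectivity of $\int$. Suppose that it holds for $j$, and write $F_b=z^j\varphi+O(z^{j+1})$. The Bianchi identity gives $d\varphi=0$. The holonomy around a triangle is $1+z^j\int\varphi+O(z^{j+1})$, so $\int\varphi$ is the coefficient of $z^j$ in $s(x(z))$. If $j<k$ this coefficient is zero, and hence $\varphi=d\eta$ with $\int\eta=0$. Replacing $b$ by $b-z^j\eta$ makes $F_b=O(z^{j+1})$, and keeps the parallel transports modulo $z^{j+1}$. By adding a term of order $z^{j+1}$ we correct them modulo $z^{j+2}$. This proves the claim.

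For $j=k$ we obtain $F_b=z^k\varphi+O(z^{k+1})$ with $d\varphi=0$ and $\int\varphi=c$. Thus $dc=0$. Since $a$ and $b$ are $i\R$-valued on $T$, the Chern--Simons formula and Stokes' theorem give
\[
\int_X\langle F_b\wedge F_b\rangle
=\int_T\bigl(\langle a\wedge da\rangle-\langle b\wedge db\rangle\bigr)
=\delta\int_T\langle\widetilde m\wedge db\rangle=0 .
\]
The coefficient of $z^{2k}$ on the left is $q(c,c)$.
\end{proof}

\begin{proposition}\label{prop:zeros}
Let $R^\circ\subset R$ be compact. Let $N$ be a subbundle of the trivial bundle $C^2$ over a neighbourhood of $R^\circ$ in $V$, which is negative at the points of $R^\circ$. Then, on a smaller neighbourhood, $s(x)\in N_x$ only if $s(x)=0$. For a homotopy of such subbundles one neighbourhood serves for all parameters.
\end{proposition}
\begin{proof}
Otherwise compactness and Lemma~\ref{lem:isotropic} give a negative subspace containing a unit cocycle $c$ with $q(c,c)=0$. This is impossible.
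\end{proof}

By Lemmas~\ref{lem:const} and~\ref{lem:exist} we can choose an invariant polarization $N$ over $R'$. Since negativity is open, we may assume that $N$ extends to a smooth invariant subbundle over an invariant open neighbourhood $O$ of $R'$. Let $s^+$ be the section of $C^+=C^2/N$ given by $s$. After shrinking $O$, Proposition~\ref{prop:zeros} shows that
\[
(s^+)^{-1}(0)=R'.
\]
At an abelian point with regular $\alpha$, the cohomology of $C$ is $H^*(X;\R)$. The groups \eqref{eq:CN} are then $\R$, $\R$, $0$. Since $R'$ is connected, we have over all of it
\begin{equation}\label{eq:rank}
\rank C^+=\dim C^1-\dim C^0 .
\end{equation}

\subsection{Orientability}
\begin{proposition}\label{prop:orient}
The bundle $C^+$ is orientable over $R'$, and hence over $O$ if $O$ is small enough.
\end{proposition}
\begin{proof}
Since $R'$ is semi-algebraic, it suffices to consider a loop in $R'$. We first compare $C^+$ with an analytic index class over this loop, and then apply (III).

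By (II) there is a closed simply connected manifold $J$ such that $M=Z_{\rm top}\#J$ has a smooth structure. We pull back our flat connections by the map $M\to Z$ which collapses the punctured $J$. Choose a metric on $M\cup_TD$ which is a product near $T$. Near $T$ the flat bundle $\g$ splits as $i\R\oplus L$. We continue the summand $i\R$ over $D$, and the summand $L$ over a cylinder $T\times[0,\infty)$. Let $\widehat\Omega$ denote forms with these coefficients. Thus a form is a $\g$-valued form on $M$, together with continuations of its two components over $D$ and over the cylinder respectively.

We use the ordinary $L^2$ Sobolev completions. Stokes' theorem holds for $\int\langle\,\cdot\wedge\cdot\,\rangle$, summed over the three pieces, since the terms on $T$ cancel. The coefficient system on the cylindrical end is acyclic on $T$. Hence the usual Fredholm and Hodge theory holds (\cite[Section~4]{APS}, \cite[Chapter~3]{Don02}), and the cylinder contributes no cohomology. So the cohomology $\widehat H^*$ of $\widehat\Omega$ is that of the complex defined like $C$ with $M$ in place of $Z$. The complexes
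\[
\cK=\bigl(\widehat\Omega^0\xrightarrow{\ d\ }\widehat\Omega^1\xrightarrow{\ d^+\ }\widehat\Omega^+\bigr)
\]
form a Fredholm family. Their cohomology groups are $\widehat H^0$, $\widehat H^1$, and the quotient of $\widehat H^2$ by the anti-self-dual harmonic forms.

Choose a smooth partition of unity on $M\cup D$ subordinate to the preimages of the open stars of $X$. The associated Whitney forms give a chain map $C\to\widehat\Omega$, which is continuous along the loop and induces the pull-back in cohomology. Note that the form of a simplex not in $D$ vanishes near $D$, since $D$ is full. Let $\widetilde C$ be obtained from $C$ by adding, in degree $2$, the constant orthogonal summand $\g\otimes H^2(J;\R)$ with its intersection form. We map this summand to closed forms with compact support in the punctured $J$, where the flat bundle is trivial. The resulting map $\widetilde C\to\widehat\Omega$ is an isomorphism on $H^0$, $H^1$ and $H^2$, and preserves the forms. Lemma~\ref{lem:compare} now gives
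\[
\ind\cK=\ind^+\widetilde C=[C^0]-[C^1]+[C^+]+[\g\otimes H^+(J)].
\]
All bundles on the right other than $C^+$ are trivial, so $w_1(C^+)=w_1(\ind\cK)$.

Fix a real $1$-form $\chi$ on $D$ which, near $T$, is the pull-back of a closed form representing $m|_T$. Adding $i\alpha\chi$ to the flat connection $u$ on $D$, we extend our loop to a loop of $\SU$-connections on the closed smooth manifold $M\cup D$. Over $D$ these are $\UU$-connections. Consider the following four families of operators $d^*\oplus d^+$:
\begin{itemize}
\item $\mathcal D_1$ on $M\cup D$, with coefficients in $\g$;
\item $\mathcal D_2$ on $T\times\R$, with coefficients in $L$;
\item $\mathcal D_3$ on $\widehat\Omega^1$, so that $\ind\mathcal D_3=-\ind\cK$;
\item $\mathcal D_4$ on $(T\times(-\infty,0])\cup D$, with coefficients in $L$.
\end{itemize}
Over a collar of $T$, each of $\mathcal D_1\oplus\mathcal D_2$ and $\mathcal D_3\oplus\mathcal D_4$ contains two copies of the $L$-valued operator. The two sums differ only by interchanging the continuations of these copies on one side of the collar. We identify their domains, and their targets, by rotating the two copies through an angle which goes from $0$ to $\pi/2$ across the collar. The operators then differ by a compactly supported term of order zero, which is a compact operator. Hence
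\[
\ind\mathcal D_1+\ind\mathcal D_2=\ind\mathcal D_3+\ind\mathcal D_4 .
\]
The families $\mathcal D_2$ and $\mathcal D_4$ are complex linear, and $w_1(\ind\mathcal D_1)=0$ by (III). Therefore $w_1(\ind\cK)=0$.
\end{proof}

\section{On the abelian representations and the signature}\label{sec:ab}
In this section we study the complex $C$ over the annulus $\A$ of \eqref{eq:abelian}. Under the stabilizer $\UU$ it splits as
\[
C=C^*(X;i\R)\oplus C_L,\qquad C_L=C^*(Z,T;L),
\]
and an invariant polarization splits accordingly. The summand $C_L$ is a Hermitian quadratic complex. Since $\alpha_0$ and $\alpha_1$ are regular, the Mayer--Vietoris sequence shows that it is acyclic over $\partial\A$. Thus we have a class $\ind^+C_L\in K(\A,\partial\A)$.

\begin{proposition}\label{prop:chern}
The first Chern number of $\ind^+C_L$ is $\pm(\sigma(\alpha_1)-\sigma(\alpha_0))$.
\end{proposition}
\begin{proof}
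Put $\omega=e^{2i\alpha}$ and $\tau=e^{2it}$. We shall replace $(C_L)_N$ by a complex whose terms do not depend on $t$.

\emph{Step 1.} Cut $Z$ open along $E_0$. The result $Y$ contains two copies $E_-$ and $E_+$ of $E_0$. Attach two copies of the manifold $B$ of Section~\ref{sec:prelim}, with the same triangulation and opposite orientations, to obtain
\[
P=B_-\cup_{E_-}Y\cup_{E_+}B_+ .
\]
We extend $m$ over $B$ and take coefficients in $\C_\omega$. Let $C(Y)$, $C(B)$ and $C(P)$ denote the cochains which vanish on the part of the boundary fibred by meridians. That part is acyclic, so $C(P)$ is a self-dual Hermitian quadratic complex over $I$. Choose a polarization of it over $I$, with quotient $C^+(P)$.

We can identify $C_L$ with $\{c\in C(Y)\mid c|_{E_+}=\tau c|_{E_-}\}$. Put
\[
G=\{c\in C(P)\mid c|_{B_+}=\tau c|_{B_-}\}.
\]
Then there are exact sequences
\begin{gather}
0\to G\to C(P)\to C(B)\to0,\label{eq:G1}\\
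0\to C^*(B,\partial B)\xrightarrow{\ j\ }G\to C_L\to0,\label{eq:G2}
\end{gather}
where $j(y)$ equals $y$ on $B_-$, zero on $Y$, and $\tau y$ on $B_+$. The restriction $G\to C_L$ preserves the cup product forms, since the contributions of $B_-$ and $B_+$ cancel.

Choose a bundle $\cH$ over $I$ of $2$-cocycles which maps isomorphically to $H^2(B,\partial B;\C_\omega)$. Let $\widehat G$ be obtained from $G$ by adding $\cH$ in degree $1$, with differential $j$. By \eqref{eq:G2}, the restriction $\widehat G\to C_L$ is a quasi-isomorphism. Hence $\ind^+C_L=\ind^+\widehat G$.

\emph{Step 2.} We check that Lemma~\ref{lem:compare} applies to the natural map from $\widehat G$ to
\[
\cK=\bigl(C^0(P)\to C^1(P)\oplus\cH\xrightarrow{\ d+j\ }C^+(P)\bigr).
\]
At a point of $\A$, let $H=H^2(C(P))$. Let $H^-\subset H$ be the subspace given by the polarization, and let $\Lambda\subset H$ be the image of $j(\cH)$. By \eqref{eq:G1}, the complexes $G$ and $C(P)$ have the same $H^0$ and $H^1$, and $H^2(G)$ is the subspace of $H$ defined by $c|_{B_+}=\tau c|_{B_-}$. By duality on $B$, this subspace is $\Lambda^\perp$. In particular $\Lambda$ is isotropic, and $H^2(\widehat G)=\Lambda^\perp/\Lambda$.

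Since $\Lambda\cap H^-=0$, the maps $\cH\to H$ and $\cH\to H/H^-$ have the same kernel. Together with \eqref{eq:CN}, this gives condition (1). Since $\Lambda\cap(H^-)^\perp=0$, we have $\Lambda^\perp+H^-=H$. Therefore
\[
\Lambda^\perp/\Lambda\to H/(H^-+\Lambda)=H^2(\cK)
\]
is onto. Its kernel is isometric to $\Lambda^\perp\cap H^-$. This is negative definite of dimension $\dim H^--\dim\Lambda$, which is the negative index of $\Lambda^\perp/\Lambda$. So condition (2) holds, and $\ind^+C_L=\ind\cK$.

\emph{Step 3.} The terms of $\cK$ are pulled back from $I$, and we trivialize them over $I$. Up to sign, the Chern number is then the difference of the winding numbers of the torsion of $\cK$ along the two circles of $\partial\A$.

Let $\alpha$ be $\alpha_0$ or $\alpha_1$. Then $Y$ is acyclic, so $C(P)$ has cohomology only in degree $2$. Moreover $H=\cH\oplus\cH$ with the form $h\oplus(-h)$, where $h$ is the non-degenerate form of $B_-$. In $\cK$ only $j$ depends on $t$. Hence the torsion is a constant multiple of the determinant of
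\[
\cH\to H/H^-,\qquad y\mapsto(y,\tau y).
\]
This map is invertible for every maximal negative definite subspace $H^-$, and these subspaces form a connected set. So the winding number does not depend on $H^-$. Split $\cH=\cH_+\oplus\cH_-$ into orthogonal positive and negative parts for $h$, and take $H^-=\cH_-\oplus\cH_+$. The map becomes $(y_+,y_-)\mapsto(y_+,\tau y_-)$. As $\tau=e^{2it}$, the winding number is
\[
2\dim\cH_-=2g-\operatorname{sign}h .
\]
Finally $\operatorname{sign}h=\pm\sigma(\alpha)$, where the sign depends only on the orientation of $B_-$.
\end{proof}

\section{On the irreducible representations of a concordance group}\label{sec:main}
We can now state the main result. Recall that concordances are only assumed to be locally flat.

\begin{theorem}\label{thm:main}
Let $W$ be the exterior of a concordance from $K_0\subset S^3$ to $K_1\subset\Sigma$, and let $\alpha\in(0,\pi)$. Suppose that
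\[
\Delta_{K_0}(e^{2i\alpha})\,\Delta_{K_1}(e^{2i\alpha})\neq0\quad\text{and}\quad\sigma(\alpha)\ne0 .
\]
Then there is a representation $\rho\colon\pi_1(W)\to\SU$ such that
\begin{enumerate}
\item $\tr\rho(\mu)=2\cos\alpha$;
\item the restrictions of $\rho$ to $\pi_1(E_0)$ and $\pi_1(E_1)$ are both irreducible;
\item $\rho$ lies in the path component of the trivial representation in $R(W)$.
\end{enumerate}
In particular, if $K_0$ has non-zero signature, there is such a representation with $\tr\rho(\mu)=0$.
\end{theorem}

For the proof we count the zeros of $s^+$ over the two ends of $I$. We first observe that for $\alpha\in\{\alpha_0,\alpha_1\}$ the abelian configurations form an open and closed part of the level $R'_\alpha$ of $R'$. Indeed, by \eqref{eq:CN} the section $s^+$ is transverse to zero along them, and $H^1=\R$ is accounted for by the parameter $t$. Hence the irreducible part $R^*_\alpha$ of $R'_\alpha$ is compact.

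The connected group $\cG/\{\pm1\}$ acts freely near $R^*_\alpha$. With $\alpha$ fixed, the quotient is an oriented manifold, whose dimension is $\rank C^+$ by \eqref{eq:rank}. We fix one orientation of $C^+$ over $O$ by Proposition~\ref{prop:orient}. Let $e(\alpha)\in\Z$ be the Euler number of $s^+$ at $R^*_\alpha/\cG$, that is, the signed number of nearby zeros of a small generic perturbation. It is additive over decompositions of $R^*_\alpha$ into invariant open and closed subsets.

\begin{proposition}\label{prop:jump}
We have $e(\alpha_1)-e(\alpha_0)=\pm(\sigma(\alpha_1)-\sigma(\alpha_0))$.
\end{proposition}
\begin{proof}
Choose a maximal tree of $X$ containing maximal trees of $T$, $D$ and $Z$. Let $O_0\subset O$ be the slice on which $u=1$ on the tree edges in $D$ and $A=1$ on the other tree edges. Then $O/\cG=O_0/\UU$, where $\UU$ acts by conjugation. The fixed set $O_1\subset O_0$ consists of the $\UU$-valued configurations, and $\UU/\{\pm1\}$ acts freely off $O_1$. We identify $O_1\cap R'$ with $\A$.

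On a tubular neighbourhood of $O_1$ we identify $C^+$ equivariantly with the pull-back of its restriction to $O_1$. This restriction is the sum of a fixed part $C^+_\R$ and a part $C^+_L$ of weight $2$. Write $s^+=(s_\R,s_L)$ accordingly. By equivariance $s_L$ vanishes on $O_1$. Since $H^2(X;\R)=0$, the section $s_\R|_{O_1}$ cuts out $\A$ transversally.

The normal bundle $\mathcal N$ of $O_1$ consists of the $L$-valued $1$-cochains vanishing on the tree. Over $\A$ it is a complement to $dC^0_L$ in $C^1_L$, and $d$ is injective on $C_L^0$. Thus the normal derivative
\[
\ell\colon\mathcal N|_{\A}\to C^+_L
\]
of $s_L$ is a complex linear map, invertible over $\partial\A$, which represents $\ind^+C_L$ up to sign.

Take the real oriented blow-up of $O_0$ along $O_1$, and divide by the free action of $\UU/\{\pm1\}$. We obtain an oriented manifold with corners, of dimension $\rank C^++1$. Its faces are the two levels $\alpha_0$, $\alpha_1$ and the projective bundle $\mathbb P(\mathcal N)$. Let $r$ be an invariant function which is the distance to $O_1$ near $O_1$, is positive elsewhere, and equals $1$ outside a smaller tube. The section $(s_\R,s_L/r)$ extends smoothly to the blow-up. Its zero set is compact and misses the corners. Hence its Euler numbers on the three faces, with the boundary orientations, add up to zero.

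The two levels contribute $\pm(e(\alpha_1)-e(\alpha_0))$. On the third face the equation $s_\R=0$ restricts us to $\mathbb P(\mathcal N|_\A)$. There the remaining equation is given by the restriction of $\ell$ to the tautological line. Perturb $\ell$ so that $\det\ell$ has transverse zeros. Over each of them lies exactly one solution, namely the kernel of $\ell$. Its sign is that of the zero of $\det\ell$, up to one global sign, since $\A$ is connected. Thus this face contributes the Chern number of $\ind^+C_L$ up to sign, and we apply Proposition~\ref{prop:chern}.
\end{proof}

An irreducible representation of $\pi_1(Z)$ may be abelian on a knot group. We next show that such representations are not counted.

\begin{proposition}\label{prop:vanish}
Let $\alpha\in\{\alpha_0,\alpha_1\}$ and $k\in\{0,1\}$. Let $R^\circ\subset R^*_\alpha$ be an invariant open and closed subset, all of whose points are abelian on $E_k$. Then $R^\circ$ contributes zero to $e(\alpha)$.
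\end{proposition}
\begin{proof}
By Lemma~\ref{lem:exist} and Proposition~\ref{prop:zeros}, we may compute the contribution with any invariant polarization over $R^\circ$. We construct one for which some of the equations are already overdetermined.

Let $U=X\setminus(S_k\times(0,1))$. Let $V_U$ be the space of configurations on $U$ with $\alpha$ fixed, $\cG_U$ its gauge group, and $R_U\subset V_U$ the image of $R^\circ$. The group $\pi_1(Z)$ is generated by $\pi_1(Z\cap U)$ and $\pi_1(T)$, and the latter is mapped into $\UU$. Hence the points of $R_U$ have stabilizer $\{\pm1\}$.

Restriction of cochains gives an exact sequence
\[
0\to C_\flat\to C\to C_U\to0 .
\]
Over $R^\circ$, the restriction of $C$ to $S_k$ has cohomology
\[
H^*(S_k;\R)\oplus H^*(E_k,\partial E_k;\C_\omega)=H^*(S^3;\R),\qquad\omega=e^{2i\alpha},
\]
since $\alpha$ is regular. So $H^p(C_\flat)$ is $\R$ for $p=1,4$ and zero otherwise. It follows that $H^2(C)\to H^2(C_U)$ is an isomorphism. It also follows that the map $\cZ\to\cZ_U$ on $2$-cocycles is onto, with kernel $\cZ_\flat=dC^1_\flat$. This kernel has the constant dimension
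\begin{equation}\label{eq:neck}
\dim\cZ_\flat=\dim C^1_\flat-\dim C^0_\flat-1 .
\end{equation}

The form which $q$ induces on $\cZ_U$ comes from a continuous invariant form on $C^2_U$ over $R_U$. To see this, note that the differential from $1$-cochains to $2$-cochains on $\partial U=S_k\times\{0,1\}$ has constant rank. Let $\kappa$ be its Moore--Penrose inverse, followed by extension by zero to $U$. For $c\in C^2_U$ put $c'=c-d\kappa(c|_{\partial U})$, and let $q_U(c,c)$ be the cup square of $c'$ evaluated on $U$. If $c$ is a cocycle, then $c'$ vanishes on $\partial U$, because $\partial U$ has no cohomology in degree $2$. So $c'$ extends by zero to a cocycle of $C$, on which $q$ takes the value $q_U(c,c)$.

Thus $(C_U,q_U)$ is a quadratic complex over $R_U$, and its function $\nu_U$ is the constant $\nu-\dim C^2_\flat+\dim\cZ_\flat$. Choose an invariant polarization $N_U$, extended smoothly to a neighbourhood of $R_U$. Let $\widehat N\subset C^2$ be its preimage. Over $R^\circ$, let $N$ be the orthogonal complement of $\cZ_\flat$ in $\widehat N$. Then $N$ has rank $\nu$, and $N\cap\cZ$ injects into $N_U\cap\cZ_U$. So $N$ is a polarization. We extend it to a neighbourhood of $R^\circ$ as an invariant subbundle of $\widehat N$.

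With this choice $C^+$ maps onto the pull-back of $C^+_U=C^2_U/N_U$. The image of $s^+$ is the pull-back of the section $s_U^+$ given by the curvature on $U$. By \eqref{eq:rank} and \eqref{eq:neck},
\[
\rank C^+_U=\rank C^+-\dim\cZ_\flat=\dim C^1_U-\dim C^0_U+1=\dim(V_U/\cG_U)+1 .
\]
Therefore an arbitrarily small invariant perturbation of $s^+_U$ has no zero on a fixed neighbourhood of $R_U$. Lifting it to $C^+$, we obtain an arbitrarily small invariant perturbation of $s^+$ with no zero on a fixed neighbourhood of $R^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First suppose that $\alpha$ is regular, and put $\alpha_1=\alpha$. Choose a regular $\alpha_0<\alpha_1$ so small that $\sigma(\alpha_0)=0$ and that the second assertion of Lemma~\ref{lem:isolated} applies. All points of $R^*_{\alpha_0}$ are then abelian on $E_0$, so $e(\alpha_0)=0$ by Proposition~\ref{prop:vanish}. By Proposition~\ref{prop:jump},
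\[
e(\alpha)=\pm\sigma(\alpha)\ne0 .
\]

Let $R_k\subset R^*_\alpha$ be the set of points which are abelian on $E_k$. It is closed, and it is open by Lemma~\ref{lem:isolated}. By Proposition~\ref{prop:vanish}, both $R_0$ and $R_1\setminus R_0$ contribute zero. So some point of $R^*_\alpha$ lies outside $R_0\cup R_1$, and its restriction $\rho$ to $\pi_1(W)$ satisfies (1) and (2). Since $R'$ is connected and contains the abelian configurations, $\rho$ lies in the connected component of the trivial representation. This is a path component, because $R(W)$ is a real algebraic set.

In general, choose regular values $\beta_j\to\alpha$ with $\sigma(\beta_j)=\sigma(\alpha)$, and representations $\rho_j$ for them. A subsequence converges to a representation $\rho$ satisfying (1) and (3). If $\rho$ were abelian on $E_k$, then by Lemma~\ref{lem:isolated} so would be $\rho_j$ for large $j$ in this subsequence. Hence (2) holds as well. The last assertion is the case $\alpha=\pi/2$, since $\Delta_{K_k}(-1)$ is odd.
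\end{proof}

\section{Applications}
In this section we draw three consequences of Theorem~\ref{thm:main}. In the first two we assume that
\begin{equation}\label{eq:hyp}
\sigma(\alpha)\ne0\quad\text{for some $\alpha$ with }\Delta_{K_0}(e^{2i\alpha})\neq0 .
\end{equation}
Then the hypotheses of the theorem hold for all $\alpha$ in some open interval.

\begin{corollary}
Assume \eqref{eq:hyp}. For every concordance from $K_0$, the images of both knot groups in $\pi_1(W)$ contain non-abelian free groups. In particular $\pi_1(W)$ is not amenable.
\end{corollary}
\begin{proof}
Take $\rho$ as in the theorem, with $\alpha/\pi$ irrational. The closure of $\rho(\pi_1(E_k))$ is non-abelian and contains the circle generated by $\rho(\mu)$. It is therefore either $\SU$ or the normalizer of this circle. In the second case we would have a surjection $\pi_1(E_k)\to\Z/2$ killing $\mu$, which is impossible. So the image is dense, and the Tits alternative~\cite{Tit} applies.
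\end{proof}

For a knot $K$, consider the pairs of eigenvalues of the meridian and the longitude on a common eigenvector, for all irreducible $\mathrm{SL}_2(\C)$-representations of the knot group. Let $\mathcal E_K\subset(\C^*)^2$ be the Zariski closure of this set. It has dimension at most one, and its curves define factors of the $A$-polynomial~\cite{CCGLS}.

\begin{corollary}
Assume \eqref{eq:hyp}. If $K_1$ is topologically concordant to $K_0$, then $\mathcal E_{K_0}$ and $\mathcal E_{K_1}$ contain a common curve on which the eigenvalue of the meridian is not constant. Thus the two $A$-polynomials have a common factor coming from irreducible representations.
\end{corollary}
\begin{proof}
The product $T^2\times[0,1]\subset\partial W$ identifies the two meridians. It also identifies the two longitudes, since they are null-homologous in $W$. Hence for every $\alpha$ in an interval the theorem gives a point of $\mathcal E_{K_0}\cap\mathcal E_{K_1}$ with meridional eigenvalue $e^{i\alpha}$.
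\end{proof}

For the last application we use the correspondence of F.~Nagasato and Y.~Yamaguchi~\cite{NY} between trace-free representations and representations of double branched covers. Let $\rho(\mu)$ be trace-free. For $\gamma$ of even homology class $[\gamma]\in\Z$, put
\[
\Phi(\rho)(\gamma)=(-1)^{[\gamma]/2}\rho(\gamma).
\]
Then $\Phi(\rho)$ kills the squares of meridians, so it is a representation of the group of the double branched cover. For a knot $K\subset S^3$, the map $\Phi$ sends irreducible metabelian representations to non-trivial abelian ones, and the other irreducible representations to irreducible ones. There are $(|\Delta_K(-1)|-1)/2$ conjugacy classes of the first kind \cite[Sections~4--6]{NY}.

\begin{corollary}\label{cor:cover}
Let $\widetilde W$ be the double cover of $S^3\times[0,1]$ branched along a locally flat concordance between knots $K_0$, $K_1$ of non-zero signature. Then $\pi_1(\widetilde W)$ has an $\SU$-representation which is non-trivial on both boundary components. It is irreducible on the component over $K_k$ if $|\Delta_{K_k}(-1)|=1$.
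\end{corollary}
\begin{proof}
The group $\pi_1(\widetilde W)$ is the quotient of the index two subgroup of $\pi_1(W)$ by the squares of meridians. So the formula for $\Phi$ applies to the trace-free representation of Theorem~\ref{thm:main}, and it commutes with restriction to the two ends.
\end{proof}

\begin{example*}
The torus knot $T_{3,5}$ has signature $\pm8$, and its double branched cover is the Poincar\'e sphere. This sphere bounds a contractible topological manifold~\cite{FQ}. The interior connected sum of two oppositely oriented copies is the simply connected homology cobordism mentioned in the introduction. By Corollary~\ref{cor:cover}, it is not the double branched cover of any locally flat concordance from $T_{3,5}$ in $S^3\times[0,1]$.
\end{example*}

\end{document}
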